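# Algebraicity of the non-abelian Hodge locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Simpson's conjecture that the non-abelian Hodge locus of a smooth projective family is algebraic. We also answer a question of Deligne: in any topologically locally trivial family of smooth varieties, only finitely many integral local systems of given rank underlie a variation of Hodge structure on some fibre, up to monodromy. There is no restriction on the rank, the weight or the monodromy group.

## 1. Introduction

Throughout, *VHS* means polarizable complex variation of Hodge structure. Call a $\mathbb Z$-local system *Hodge* if its complexification underlies a VHS. This includes the local system of every polarized $\mathbb Z$-variation.

### Previous results

Deligne [De] proved that a fixed smooth variety carries only finitely many Hodge local systems of given rank. He asked whether this holds uniformly in families [De, Question 3.13].

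For a smooth projective family $\mathcal Y\to S$, the Hodge local systems of rank $r$ on the fibres form the *non-abelian Hodge locus* in the relative de Rham moduli space $M_{dR}(\mathcal Y/S,r)$. Simpson proved that it is analytic and proper over $S$, hence algebraic when $S$ is projective. He conjectured that it is always algebraic [Si3, 12.1–12.3]. This is the non-abelian analogue of the theorem of Cattani–Deligne–Kaplan [CDK].

Landesman and Litt [LL] proved that integral variations with infinite monodromy on an *analytically* very general curve of genus $g$ have rank at least $2\sqrt{g+1}$. They asked whether the exceptional loci are algebraic [LL, Question 8.2.1].

The strongest previous result is due to Engel and Tayou [ET]. They settled these questions for $\mathbb Q$-anisotropic monodromy, where period maps have compact target and the monodromy contains no nontrivial unipotent element. For non-unitary $\mathrm{SL}_2(\mathbb R)$-local systems on closed curves, Hu and Zuo [HZ] showed that a positive-dimensional component is algebraic exactly when the monodromy is discrete. Their examples show that integrality cannot be dropped.

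### New results

**Theorem A (Deligne's question).** *Let $\mathcal Y\to S$ be a topologically locally trivial family of smooth connected quasi-projective varieties over a variety $S$. The Hodge local systems of rank $r$ on all the fibres fall into finitely many classes under parallel transport in $S$.*

*In particular, for $2g-2+n>0$, only finitely many mapping class group orbits of conjugacy classes of representations $\pi_1(\Sigma_{g,n})\to \mathrm{GL}_r(\mathbb Z)$ are Hodge for some complex structure.*

**Theorem B (Simpson's conjecture).** *For every smooth projective family $\mathcal Y\to S$, the non-abelian Hodge locus is a closed algebraic subvariety of $M_{dR}(\mathcal Y/S,r)$, finite over $S$. Its map to the Dolbeault moduli space $M_{Dol}(\mathcal Y/S,r)$ is algebraic.*

**Theorem C (the question of Landesman–Litt).** *For $\rho:\pi_1(\Sigma_{g,n})\to\mathrm{GL}_r(\mathbb Z)$, let $H_\rho$ be the locus in Teichmüller space where $\rho$ is Hodge. Each irreducible component of $H_\rho$ has closed algebraic image in $\mathcal M_{g,n}$. For fixed $g,n,r$, only finitely many subvarieties arise in this way.*

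**Corollary D.** *For number fields of bounded degree, the bound $2\sqrt{g+1}$ of [LL] holds on a dense Zariski open subset of $\mathcal M_{g,n}$. In particular it holds for curves over $\overline{\mathbb Q}$ in that subset.*

The proof is not effective.

### Method

The main task is to bound the traces of Hodge local systems on a degenerating sequence of curves. We use induction on the orders of magnitude of the neck lengths. Cut the necks of length at least comparable to $Y$, and suppose the traces on each piece are already bounded.

After an exponentially small perturbation, the semisimplification on each piece is an exact VHS on a punctured curve (§5). The paths in that curve then carry an admissible variation of mixed Hodge structure, as in Hain's theory of relative completion [Ha]. We show that parallel transport is bounded for a suitably weighted Hodge norm on these paths (§4).

The trace of a loop crossing the cut necks is therefore the value of an integral, approximately Hodge vector of bounded norm. Such vectors are bounded (§3). A positivity argument closes the induction (§6).

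The use of approximate Hodge classes comes from [CDK], the reduction to curves is as in [ET], and the use of o-minimality follows [BKT].

## 2. Preliminaries

### 2.1. Sequences

We prove uniform statements by considering sequences. We fix a nonprincipal ultrafilter on $\mathbb N$, suppress the index, and assert statements for almost all indices. An object is *fixed* if it does not depend on the index. Ranks and topological types are always fixed.

Write $a\lesssim b$ if $a\le Cb$ with $C$ fixed, $a\asymp b$ if $a\lesssim b\lesssim a$, and $a\ll b$ if $a/b\to0$. Bounded sequences converge, and bounded integers are fixed.

Given a scale $Y\to\infty$, a quantity is *negligible* if it is at most $e^{-cY}$ for a fixed $c>0$. The sign $\approx$ means equality up to a negligible error. Factors $e^{o(Y)}$ do not affect negligibility.

### 2.2. Plumbing

Fix a stable pointed curve $C_0$, and let $C_\nu$ be the components of its smooth unmarked part. We obtain its deformations by deforming the $C_\nu$ with a parameter $\mu$ and gluing coordinate discs at each node $e$ by
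$$zz'=t_e=e^{2\pi i\tau_e}.$$
The choice of $\tau$ marks the curve, and integer translations of $\tau$ are Dehn multitwists. Our sequences of curves always have $(\mu,t)\to0$ and $\operatorname{Re}\tau$ bounded.

Such a curve consists of compact *thick parts*, *necks* and *legs*. A neck is a flat cylinder of circumference $1$ and length $Y_e=\operatorname{Im}\tau_e$. A leg is a half-infinite flat cylinder at a cusp. We use this conformal metric, and let $d$ be $1$ plus the distance to the thick parts.

Cutting some necks at their midpoints produces *pieces*, whose half-necks we also call legs. Setting $t_e=0$ for the cut necks completes each piece to a punctured curve.

We consider local systems that are unipotent around necks and cusps. They are described by an affine variety $\mathcal R$ of *gluing data*: representations of the groups $\pi_1(C_\nu)$, and matrices $g_e$ intertwining the monodromy logarithms $N_e$. Changes of frame on the $C_\nu$ are *gauge transformations*.

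For a complex vector $\lambda$, let $\mathrm{tw}_\lambda$ replace $g_e$ by $e^{\lambda_eN_e}g_e$. This also acts on characters. By gluing Deligne extensions, $R\in\mathcal R$ defines a logarithmic connection that is holomorphic in $(\mu,t,R)$, including at $t_e=0$. With a suitable sign convention, its monodromy is $\mathrm{tw}_\tau R$.

### 2.3. Filtrations

We use the following standard facts about a VHS with unipotent local monodromy on a curve [Sc, De, Si1, SS].

* **(H1)** The period map is uniformly Lipschitz for the hyperbolic metric. Thus the Higgs field satisfies $|\theta|\lesssim 1/d$. All its derivatives are bounded on *rescaled discs*, meaning discs of radius $\asymp d$ in the universal cover, rescaled to unit size.
* **(H2)** The Hodge filtration extends by subbundles to the Deligne extension, and $\deg F^p$ is a universal constant times $\int|\theta|_{\mathrm{gr}^p}|^2$. These degrees are therefore bounded in terms of $g,n,r$.
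* **(H3)** The VHS is an orthogonal sum of variations with irreducible monodromy. Each summand is unique up to shift and has stable graded Higgs bundle.

A *filtration* of a local system will mean a Griffiths transverse filtration of its Deligne extension by subbundles, with indices in a fixed range. Its *energy* is
$$\operatorname{en}(F)=\sum_p\deg F^p.$$
Let $F_i$ be the saturations of the filtrations induced on the factors of a composition series. Then
$$\operatorname{en}(F)\le\sum_i\operatorname{en}(F_i),\tag{2.1}$$
with equality exactly when the induced filtrations are already saturated.

If all constituents of $V$ underlie VHS on $X$, let $\operatorname{en}(V,X)$ be the sum of the energies of their Hodge filtrations, counted with multiplicity.

**Lemma 2.1.** *In this situation $\operatorname{en}(F)\le\operatorname{en}(V,X)$. If equality holds, $(V,F)$ is an iterated extension of its constituents with shifted Hodge filtrations, exact on each $F^p$.*

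*Proof.* (Compare [Si4].) By (2.1) we may assume that $V$ is irreducible, with Hodge filtration $F_0$. The sheaves
$$G^a=\bigoplus_p (F_0^p\cap F^{p+a})/(F_0^{p+1}\cap F^{p+a})$$
are Higgs subsheaves of $\mathrm{gr}_{F_0}V$. Since $\deg V=0$,
$$\sum_a\deg G^a=\sum_{p,q}(q-p)\deg \mathrm{gr}^q_F\mathrm{gr}^p_{F_0}V=\operatorname{en}(F)-\operatorname{en}(F_0).$$
By stability each $\deg G^a\le0$. If all these degrees vanish, each $G^a$ is zero or everything, so $F$ is a shift of $F_0$. ∎

**Lemma 2.2.** *Let $F(\zeta)=e^{\zeta N}\Psi(q)$, with $q=e^{2\pi i\zeta}$, be a filtration near a cusp. Let $Q$ be a flat Hermitian form and $Y\ge1$. Suppose that in some flat frame:*

1. *$(Q,YN,\Psi(0))\to(\tilde Q,\tilde N,\tilde F)$, and $\tilde N$ has the Jordan type of $N$;*
2. *$\tilde Q$ polarizes $e^{iy\tilde N}\tilde F$ for all large $y$;*
3. *$\operatorname{dist}(\Psi(q),\Psi(0))\lesssim|q|^{1/2}$ for $\operatorname{Im}\zeta\ge Y$.*

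*Then $Q$ polarizes $F(\zeta)$ whenever $\operatorname{Im}\zeta\gg Y$.*

*Proof.* After a change of frame tending to $1$, we have $Q=\tilde Q$ and $YN=\tilde N$. Put $F_1=\Psi(0)$ and $W=W(\tilde N)$. By [Sc, SS], $(W,\tilde F)$ is a polarized mixed Hodge structure, so powers of $\tilde N$ are strict for $\tilde F$. Semicontinuity and transversality give
$$\dim \tilde N^lF_1^p\ge\dim\tilde N^l\tilde F^p=\dim(\tilde F^{p-l}\cap\operatorname{im}\tilde N^l)\ge\dim(F_1^{p-l}\cap\operatorname{im}\tilde N^l)\ge\dim \tilde N^lF_1^p.$$
So $F_1$ and $\tilde F$ meet $\ker\tilde N^l$ and $\operatorname{im}\tilde N^l$ in the same dimensions.

Take $l$ maximal with $\tilde N^l\ne0$, and repeat the argument on $\ker\tilde N^l/\operatorname{im}\tilde N^l$. Inductively, $F_1$ and $\tilde F$ have the same position relative to $W$. Hence $F_1=p\tilde F$, where $p\to1$ preserves $W$.

Let $G$ be an infinitesimal isometry that grades $W$ and satisfies $[G,\tilde N]=-2\tilde N$. For $y=\operatorname{Im}\zeta/Y\to\infty$,
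$$y^{G/2}e^{iy\tilde N}\Psi(q)=e^{i\tilde N}y^{G/2}\Psi(q)\longrightarrow e^{i\tilde N}\mathrm{gr}^W\tilde F.$$
The limit is polarized, and this is an open condition. ∎

In a holomorphic family of logarithmic connections on possibly nodal curves, the transverse flags of subsheaves form a closed subspace $\mathcal Q$ of a product of relative Quot spaces. For given ranks and degrees it is proper over the base.

**Lemma 2.3.** *Let $L$ be a fixed irreducible local system, unipotent at the cusps. Let $X\to X_0$ in Teichmüller space, and let $F$ be a filtration of $L$ on $X$. Then $F$ is a Hodge filtration if and only if $L$ underlies a VHS on $X_0$ and $\operatorname{en}(F)=\operatorname{en}(L,X_0)$. In that case $F$ converges in $\mathcal Q$ to a Hodge filtration.*

*Proof.* Suppose $F$ is a Hodge filtration. By (H1), the variations converge in orthonormal frames to a VHS on $X_0$ with the same character and energy.

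Conversely, assume the energy equality. The degrees of $F$ are bounded above and have fixed sum, so $F$ has a limit in $\mathcal Q$. By Lemma 2.1 the limit is saturated and is a Hodge filtration. Thus $F$ converges uniformly. It is polarized where $d\lesssim1$ by continuity, and elsewhere by Lemma 2.2 with $Y=1$. ∎

Consequently the Hodge filtrations form an open and closed subset of $\mathcal Q$. The locus $H_L$ where $L$ underlies a VHS is closed analytic. After normalizing the shift, the Hodge filtration varies holomorphically over any smooth base mapping to $H_L$.

## 3. Approximate Hodge classes

*VMHS* means admissible graded-polarized variation of $\mathbb Q$-mixed Hodge structure. Let $\sigma:\mathrm{gr}^W\mathcal H_{\mathbb C}\to\mathcal H_{\mathbb C}$ be Deligne's splitting. It is functorial, it respects $F$ and tensor operations, and
$$\kappa:=\sigma^{-1}\bar\sigma=1+\sum_{p,q<0}\kappa^{p,q}.$$
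Following [KNU, §12], we use the weighted norm
$$\Big|\sigma\Big(\sum_w v_w\Big)\Big|_Y^2=\sum_wY^w|v_w|^2,$$
where $|v_w|$ is the Hodge norm on $\mathrm{gr}^W_w$.

A morphism of polarized pure variations has constant singular values. Hence a morphism of VMHS is bounded for these norms, and vectors in its image have preimages of comparable norm. Both statements are uniform in the point and in $Y$.

On a chart $(\Delta^*)^a\times\Delta^b$ with unipotent monodromy, write $F=e^{N(z)}\Psi(q,w)$, where $q_j=e^{2\pi iz_j}$ and $N(z)=\sum z_jN_j$. We consider points with $w\to0$, with $\operatorname{Re}z$ bounded, and with $y_j=\operatorname{Im}z_j\to\infty$. The *depth* of the point is $\max(1,y_j)$.

For a sequence in a smooth algebraic variety, we use such a chart, possibly ramified, at its limit in a normal crossings compactification. Up to $\asymp$, the depth does not depend on these choices.

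For $I\subset\{1,\dots,a\}$, the *partial limit* $\mathcal H_I$ has weight filtration $M(\sum_{j\in I}N_j,W)$ and Hodge filtration $e^{N(z)}\Psi|_{q_I=0}$. It is again a VMHS, the $N_j$ with $j\in I$ are $(-1,-1)$-morphisms of it, and relative weight filtrations are transitive [Ka, Sa].

We need the relative compactness theorem of Brosnan and Pearlstein ([BP, Lemma 7.1]; see also [HP, Theorem 1.14]).

> Order the variables so that $y_1\ge\dots\ge y_a\ge y_{a+1}=1$. There are commuting real gradings $G^j$ of the filtrations $M(N_1+\dots+N_j,W)$ such that
> $$\prod_j(y_j/y_{j+1})^{G^j/2}\,e^{-N(\operatorname{Re}z)}F$$
> stays in a compact subset of the classifying space. Each $G^j$ preserves $W$ and acts on $\mathrm{gr}^W_w$ as $w$ plus an infinitesimal isometry.

The coordinates on $\Delta^b$ are covered by translating them away from $0$ and treating them as bounded variables with $N_j=0$.

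The theorem shows that $|v|_{y_1}$ is comparable to a fixed norm of $\prod(y_j/y_{j+1})^{G^j/2}v$. Up to $\asymp$, this depends only on the filtrations for which $y_j\gg y_{j+1}$. At points of depth $\lesssim Y$ we obtain:

* **(M1)** $|\kappa|_Y\lesssim1$, and $|\cdot|_Y$ is within a factor $Y^{O(1)}$ of a fixed flat norm.
* **(M2)** If $y_j\asymp Y$ for all $j\in I$, then $\mathcal H$ and $\mathcal H_I$ have comparable norms $|\cdot|_Y$, and their Hodge filtrations differ negligibly.

Call a sequence of vectors *integral* if it lies in a fixed lattice of rational multivalued flat sections. By (M1), a negligible integral vector is zero.

**Proposition 3.1.** *At a point of depth $\lesssim Y$, let $u\ne0$ be integral, negligibly close to $F^0$, and such that $|u|_Y\lesssim1$. Then:*

1. *the distance from $u$ to $F^1$ in the norm $|\cdot|_Y$ is $\gtrsim1$, and in particular $|u|_Y\asymp1$;*
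2. *$u$ is fixed, and $z\in\{\lambda:N(\lambda)u=0\}+O(1)$.*

*Proof.* Put $I=\{j:y_j\asymp Y\}$. We use induction on $a$, treating the case $I\neq\emptyset$ first for each $a$. By (M2) we may replace $\mathcal H$ by $\mathcal H_I$.

*Step 1: $u\in W_0$.* Otherwise $u$ has a nonzero top component $u_m\in\mathrm{gr}^W_m$ with $m>0$. Then $|u_m|_{Y'}\ll1$ whenever $Y'\ll Y$.

If $a=0$, this contradicts integrality. If $I\ne\emptyset$, then $\mathrm{gr}_m^W$ depends on fewer variables, and we contradict (1) by taking $Y'\to\infty$ larger than their depth. In the remaining case we take $Y'=\max y_j$ and use the case $I\ne\emptyset$.

*Step 2: $u$ is nearly of type $(0,0)$.* Write $u=\sigma(\alpha)$. Since $u$ is real, $\alpha=\kappa\bar\alpha$. Up to a negligible error, $\alpha$ has types $(p,q)$ with $p\ge0$ and $p+q\le0$. The conjugates of these types have $p<0$, except for $(0,0)$. Also $\kappa-1$ lowers $p$. Hence $\alpha\approx\alpha^{0,0}$. Writing $u_0$ for the image of $u$ in $\mathrm{gr}^W_0$, we get
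$$u\approx\sigma(u_0),\qquad u_0\approx u_0^{0,0},\qquad\kappa u_0\approx u_0.\tag{3.1}$$
Thus $u_0\ne0$, and $|u_0|^2\approx Q(u_0,u_0)$, a nonzero rational number with bounded denominator. This proves (1).

Moreover $|u|_{Y'}\lesssim1$ for $1\le Y'\le Y$. This proves (2) if $a=0$, and otherwise reduces it to the case $I\ne\emptyset$.

*Step 3: some monodromy direction kills $u$.* By induction $u_0$ is fixed. Let $\kappa'$ be the value of $\kappa$ at $z_I=0$, so that $\kappa=e^{-2iN(y_I)}\kappa'$. By (M1) in the remaining variables, the weight $-2$ part of $\kappa'$ has unweighted norm $\ll Y$. So (3.1) gives
$$|N(y_I/Y)u_0|\to0.$$

The vectors $N_ju_0$, for $j\in I$, are fixed and nearly of type $(-1,-1)$. On their real span the squared Hodge norm therefore agrees, up to a negligible error, with a fixed quadratic form. This form is definite by (M1). Hence the nonzero vector $\lim y_I/Y$ lies in the real span of
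$$\Lambda=\{\lambda\in\mathbb Z^I:N(\lambda)u_0=0\}.$$
For $\lambda\in\Lambda$ we have $N(\lambda)u\approx\sigma(N(\lambda)u_0)=0$, so $N(\lambda)u=0$.

*Step 4: removing that direction.* Choose integer vectors $e_i$ spanning a complement to $\Lambda$. Write $z_I=\lambda+\sum\zeta_ie_i$ with $\lambda\in\Lambda_{\mathbb C}$. After changing signs, each $\operatorname{Im}\zeta_i$ is bounded or tends to $+\infty$.

The $N(e_i)$ are commuting $(-1,-1)$-morphisms. So dropping $\lambda$ gives a VMHS in the variables $\zeta_i$, $z_j$ ($j\notin I$) and $w$, with fewer than $a$ degenerating variables. The vector $u$ is still negligibly close to $F^0$, because $e^{N(\lambda)}$ fixes it and has polynomial size. By Step 2 its new norm is still bounded. Induction now gives (2). ∎

## 4. Estimates for parallel transport

### 4.1. Controlled flat bundles

Let $B$ be a curve or piece whose necks have length $\lesssim Y$, with its legs truncated at lengths $\asymp Y$. Its area is $\lesssim Y$. Call a 1-form $\alpha$ *small* if
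$$|\alpha|\lesssim1/d\quad\text{and}\quad\|\alpha\|_2\lesssim Y^{-1/2}.$$
Let $\eta$ be a cutoff function that vanishes near the boundary and equals $1$ off the outer halves of the legs, with $d\eta$ small. On those outer halves, the first bound above implies the second.

A Hermitian bundle with a flat connection $D$ is *controlled* if $D=\nabla+\psi+\beta$, where:

* $\nabla$ is unitary and $\beta$ is small;
* $\psi$ is self-adjoint and $|\psi|\lesssim1/d$;
* for some bounded endomorphism $H$,
$$\nabla(*\psi)\approx0,\qquad *\psi\approx i[H,\psi].\tag{4.1}$$

A VHS is controlled, with $\psi=\theta+\theta^*$, $\beta=0$, and $H$ the Hodge grading. It remains controlled after a negligible change of complex structure. Sums, duals and tensor products of controlled bundles are controlled.

**Lemma 4.1.** *In a controlled bundle:*

1. *If $\pi$ is the orthogonal projection onto a flat subbundle, then $[\psi,\pi]$ and $D\pi$ are small.*
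2. *A flat section $u$ with $|u|=1$ somewhere has $|u|\asymp1$ everywhere, and $\nabla u$ and $\psi u$ are small.*
3. *If $\delta^{-1}Du$ is small, then $\sup|u|\lesssim|u(x)|+\delta$ for every $x\in B$.*

*Proof.* (1) Put $\psi_\perp=(1-\pi)\psi\pi$. Flatness of the subbundle gives
$$(1-\pi)(\nabla\pi)\pi=-(1-\pi)(\psi+\beta)\pi.$$
Hence $\langle\psi,\nabla\pi\rangle=-2|\psi_\perp|^2+O(|\psi_\perp||\beta|)$.

The second identity in (4.1) gives $*\operatorname{tr}(\pi\psi)\approx i\operatorname{tr}(H[\psi,\pi])$. So $|\operatorname{tr}\pi\psi|\lesssim|\psi_\perp|$, up to a negligible error. The first identity gives $\int\langle\psi,\nabla(\eta^2\pi)\rangle\approx0$. Together these yield
$$\|\eta\psi_\perp\|_2^2\lesssim\|\eta\psi_\perp\|_2\,(\|\beta\|_2+\|d\eta\|_2)+Y^{-1}.$$
Thus $\psi_\perp$ is small, which proves (1).

(2) Apply (1) to the line spanned by $u$. Since $\psi u=\psi_\perp u+\operatorname{tr}(\pi\psi)u$, the forms $\psi u/|u|$ and $\nabla u/|u|$ are small. So $\log|u|$ is uniformly Lipschitz, and its differential has bounded $L^1$ norm by Cauchy–Schwarz. Since $B$ has bounded local geometry, the oscillation of $\log|u|$ is bounded.

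(3) Extend the trivial line bundle by the given bundle, using the closed form $-\delta^{-1}Du$. The extension is controlled. Apply (2) to its flat section $(u,\delta)$. ∎

A flag of flat subbundles, split orthogonally, gives a block diagonal flat connection $D_{\rm gr}$. By (1), $D-D_{\rm gr}$ is small, so $D_{\rm gr}$ is also controlled.

### 4.2. Mixed variations on a family of curves

For the rest of §4, let $f:\mathcal X\to S$ be a fixed algebraic family of curves with at least one cusp. We assume that $S$ is smooth and that $f$ has a section $b$.

Let $s\in S$ have depth $\ll Y$. We assume that over a chart at $s$ the family is pulled back from a plumbing family, and that $b(s)$ lies in a thick part. Let $X=\mathcal X_s$, and let $B\subset X$ be its truncation. Points of $B$ have depth $\lesssim Y$ in $\mathcal X$. Every VMHS carries the norm $|\cdot|_Y$.

**Lemma 4.2.** *Every VMHS on $\mathcal X$ is controlled on $B$.*

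*Proof.* Using $\sigma$, write $D=D_0+\sum_{k\ge1}\beta_k$. Here $D_0$ is the connection on $\mathrm{gr}^W$, and $\beta_k$ lowers weights by $k$. We must show that each $\beta_k$ is small.

Give forms their total Hodge type, and decompose $D_0=D'+D''$ into types $(1,0)$ and $(0,1)$. Transversality says that $\beta_k$ has types $(p,1-k-p)$ with $p\ge0$. Comparing the splittings $\sigma$ and $\bar\sigma$ gives $D_0\kappa+\beta\kappa=\kappa\bar\beta$. In weight $-k$ this reads
$$D_0\kappa_k+\beta_k-\bar\beta_k=R_k:=\sum_{0<j<k}(\kappa_{k-j}\bar\beta_j-\beta_j\kappa_{k-j}).\tag{4.2}$$

*The case $k=1$.* Since $\kappa_1=0$, the closed form $\beta_1$ is real of type $(0,0)$. Hence it is harmonic. It represents the class of an admissible extension of $\mathbb Q$ by a pure variation of weight $-1$. It is the derivative of the unique real lift of $1$ that lies in $F^0$.

At a cusp, admissibility provides a flat real $N$-invariant lift of $1$. Strictness provides an $N$-invariant lift in the limit $F^0$. Their difference lies in $\ker N$, so it has bounded Hodge norm. Thus, on each individual fibre, $\beta_1=D_0\xi$ near the cusp with $\xi$ bounded and harmonic. In particular $\beta_1=O(1/d)$ there.

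It follows that the unweighted integral $\int_X|\beta_1|^2$ is a constant multiple of the self-intersection of $[\beta_1]$ in intersection cohomology [Zu]. This does not depend on $s$. In the weighted norm we get $\|\beta_1\|_2\lesssim Y^{-1/2}$.

A rescaled disc covers its image $\lesssim d\lesssim Y$ times. So $\beta_1$ has bounded $L^2$ norm on it. Being harmonic, it is bounded there with all derivatives.

*The case $k\ge2$.* Suppose that for $j<k$ the form $\beta_j$ is small, and that $\beta_j$ and $\kappa_j$ have bounded derivatives on rescaled discs. Then $R_k$ is small by (M1).

The forms $D_0\kappa_k$ and $\bar\beta_k$ have types $p\le0$ and $p<0$ respectively. By (4.2), the components of $\beta_k$ with $p>0$ are those of $R_k$. The remaining component is
$$\alpha=R_k^{0,1-k}-D'\kappa^{-1,1-k}.$$
By flatness, $D''\alpha$ is a component of $-\sum_{0<j<k}\beta_j\wedge\beta_{k-j}$. The Kähler identity $(D')^*\alpha=\pm i\Lambda D''\alpha$ therefore gives an elliptic equation for the bounded section $\kappa^{-1,1-k}$.

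Interior estimates, together with (4.2), bound $\beta_k$, $\kappa_k$ and their derivatives on rescaled discs. Pairing the equation with $\eta^2\kappa^{-1,1-k}$ gives
$$\|\eta\alpha\|_2^2\lesssim\|\eta\alpha\|_2\,(\|R_k\|_2+\|d\eta\|_2)+\sum_{j<k}\|\beta_j\|_2^2.$$
So $\beta_k$ is small. ∎

Below we use the six operations and nearby cycles for mixed Hodge modules. We also use the identification of smooth mixed Hodge modules with VMHS [Sa].

**Lemma 4.3.** *Let $\mathcal H$ be a VMHS on $\mathcal X$. Let $u$ be a section over $B$ with $|Du|\lesssim1$ and $\|Du\|_2\ll Y^{-1/2}$. Then $u(b)$ is at distance $\ll1$ from $H^0(X,\mathcal H_{\mathbb C})$.*

*Proof.* Near $b$, interpolate between $u$ and its mean value in a flat frame. By the Poincaré inequality, this preserves the $L^2$ hypothesis and changes $u(b)$ by $o(1)$. So we may assume that $u$ is flat on a fixed disc about $b$.

Put $\mathcal K=\mathcal H^\vee$, and let $j$ be the inclusion that fills in the cusps. The cohomology of $j_!\mathcal K$ on $\bar X\setminus b$ is concentrated in degree $1$, and it forms a VMHS $E$ on $S$. Adjunction gives an extension on $\bar{\mathcal X}\setminus b$:
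$$0\to j_!\mathcal K\to\mathcal E\to f^*E\to0.$$
Off the cusps, $\mathcal E$ is a VMHS. Its restriction to each cusp section is $E$. This gives a flat splitting $\iota$ on each leg, which is a morphism from $E$ to the partial limit of $\mathcal E$ at that cusp. By (M2), $\iota$ is bounded where $d\asymp Y$.

The residue $E\to\mathcal K_b(-1)$ is a morphism. By Poincaré duality its image is the annihilator of $H^0(X,\mathcal H)$. So each unit vector $\phi\in\mathcal K_b$ in this annihilator is the residue of some $e\in E_s$ with $|e|_Y\lesssim Y$.

Let $\tilde e$ be the lift of $e$ orthogonal to $\mathcal K$, and put $\omega=D\tilde e$. Lemmas 4.2 and 4.1(1), applied on $X\setminus b$, give $\|\omega\|_2\lesssim Y^{1/2}$. The closed form
$$\omega'=\omega-D\big((1-\eta)(\tilde e-\iota e)\big)$$
satisfies the same bound and vanishes near the ends of the legs of $B$. Its period around $b$ is a universal nonzero multiple of $\phi$. Stokes' theorem gives
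$$|\langle u(b),\phi\rangle|\lesssim\|Du\|_2\,\|\omega'\|_2\ll1.\qquad∎$$

### 4.3. The variation of paths

Now suppose that $\chi$ is an integer-valued character of $\pi_1(X)$ that is invariant under the monodromy of $S$. Suppose that its constituents $L_i$ are unipotent at the cusps and underlie VHS on every fibre.

Write $a\mapsto\check a$ for reversal of paths, extended linearly. Let $\mathcal G_x$ be the quotient of the $\mathbb Q$-span of the fibrewise paths from $b$ to $x$ by the radical of the form
$$T(a,a')=\chi(\check a'a).\tag{4.3}$$
Then $\mathcal G$ is a local system on $\mathcal X$. It has a lattice spanned by paths, and
$$\mathcal G_{x,\mathbb C}=\bigoplus_i\operatorname{Hom}(L_{i,b},L_{i,x}).$$

**Lemma 4.4.** *$\mathcal G$ is a polarized variation of weight $0$. For each $r$ there is a VMHS $\mathcal P$ on $\mathcal X$, with a flat Hodge class $1\in b^*\mathcal P$, such that:*

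* *the fibrewise parallel transports of $1$ span every $\mathcal P_x$;*
* *for every local system $U$ on a fibre, of rank $\le r$ and with constituents among the $L_i$, parallel transport factors through a map $\rho_U:\mathcal P_x\to\operatorname{Hom}(U_b,U_x)$.*

*Proof.* The shifts in (H3) cancel in $\mathcal G$. So it has a canonical real Hodge structure, polarized by $T$. The filtration is holomorphic by Lemma 2.3.

It remains to check transversality along $S$. Locally on $S$, extend $L_i$ isomonodromically. Suppose that logarithmic vector fields lower its filtration by at most $k$ steps, with $k\ge2$. The induced map $\mathrm{gr}^p\to\mathrm{gr}^{p-k}$ depends only on the image of the vector field in $T_S$. By flatness it commutes with the fibrewise Higgs field. It is thus a nilpotent endomorphism of a stable Higgs bundle, so it vanishes.

Put $\mathcal P_1=\mathcal G$, with $1$ the constant path. Given $\mathcal P_n$, the groups $H^*(X,b;\mathcal Hom(\mathcal P_n,\mathcal G))$ are concentrated in degree $1$ and form a VMHS $E_n$ on $S$. Adjunction gives an extension
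$$0\to\mathcal G\otimes f^*E_n^\vee\to\mathcal P_{n+1}\to\mathcal P_n\to0.$$
It splits along $b$, so $1$ lifts. On each fibre, pullback to $\mathcal P_{n+1}$ kills $\operatorname{Ext}^1(\mathcal P_n,\mathcal G)$.

By induction, if $U$ has Loewy length $\le n$ and constituents among the $L_i$, then every vector of $U_b$ is the image of $1$ under some flat map $\mathcal P_n\to U$.

Let $\mathcal P\subset\mathcal P_r$ be the subsystem generated fibrewise by $1$. Taking $U=\mathcal P$ gives a fibrewise retraction onto $\mathcal P$. So $\mathcal P$ is the common kernel of the fibrewise endomorphisms that kill $1$. These endomorphisms form the VMHS $\ker(f_*\mathcal End\,\mathcal P_r\to b^*\mathcal P_r)$. Hence $\mathcal P$ is a sub-VMHS. ∎

**Proposition 4.5.** *Let $U$ be a local system on $X$ as in Lemma 4.4.*

1. *If $U$ is controlled on $B$, then $\rho_U$ has norm $\lesssim1$ at every $x\in B$.*
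2. *If $F$ is a filtration of $U$ with $\operatorname{en}(F)=\operatorname{en}(U,X)$, then $\rho_U$ preserves $F$.*

*Proof.* (1) Split a composition series of $U$ orthogonally. We first compare the metric on each summand with its Hodge metric.

Let $\iota:L_i\to(U,D_{\rm gr})$ be the inclusion of a summand, normalized to have norm $1$ at $b$. By Lemma 4.1(2), $D(\iota^*\iota)$ is small. Choose $Y'$ with $\operatorname{depth}(s)\ll Y'\ll Y$. Apply Lemma 4.3 at scale $Y'$ to $\mathcal End\,\mathcal G$, whose norm does not depend on the scale. It shows that $\iota^*\iota$ is within $o(1)$ of a scalar at $b$.

By Lemma 4.1(2), applied to $\iota$ and to its top exterior power, the two metrics are comparable on all of $B$.

If (1) fails, there is a flat map $\phi:\mathcal P\to U$ with $\sup|\phi|=1$ and $|\phi(1)|\ll1$. Regard its components $\phi_j$ as sections of $\mathcal Hom(\mathcal P,\mathcal G)$. They satisfy a triangular system
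$$D\phi_j=-\sum_{i>j}\beta_{ji}\phi_i,$$
where the $\beta_{ji}$ are small.

Suppose $\sup|\phi_i|\ll1$ for all $i>j$. By Lemma 4.3, $\phi_j(b)$ is within $o(1)$ of a flat map $\mathcal P\to\mathcal G$. That map has value $o(1)$ at $1$. Evaluation at $1$ is an injective morphism $f_*\mathcal Hom(\mathcal P,\mathcal G)\to b^*\mathcal G$, so $|\phi_j(b)|\ll1$. Lemma 4.1(3) then gives $\sup|\phi_j|\ll1$. Descending induction contradicts $\sup|\phi|=1$.

(2) For a VMHS on a curve, the hypercohomology of $F^p$ of the logarithmic de Rham complex injects into cohomology, with image $F^p$ [SZ, Sa]. We show that a flat map $\phi:\mathcal P\to U$ with $\phi(1)\in F^p$ lies in $F^p$.

By Lemma 2.1, $U$ has a filtered sub-VHS $L_i$, and by induction $\phi\bmod L_i$ lies in $F^p$. The obstruction to lifting this map within $F^p$ vanishes in $H^1(X,\mathcal Hom(\mathcal P,L_i))$. By the injectivity just recalled, a lift $\phi'\in F^p$ exists.

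Now $\phi-\phi':\mathcal P\to L_i$ sends $1$ into $F^p$. Evaluation at $1$ is strict, so $\phi-\phi'\in F^p$. ∎

## 5. Pinching long necks

Call a local system $V$ on a curve $C$ as in §2.2 *moderate* if:

* its character on each thick part is fixed, with constituents that underlie VHS on $C_\nu$;
* it has gluing data that are bounded on the thick parts and satisfy $\|g_e^{\pm1}\|\le Y_e^{O(1)}$.

Put $\operatorname{en}_0(V)=\sum_\nu\operatorname{en}(V|_\nu,C_\nu)$. A filtration is *maximal* if its energy equals $\operatorname{en}_0(V)$.

For a fixed character $\chi$, let $\Lambda_\chi$ be the lattice of Dehn multitwists about the necks that fix $\chi$. Call $\chi$ *balanced* if
$$\tau\in\Lambda_\chi\otimes\mathbb C+O(1).$$
Its constituents are then balanced too, because $\Lambda_\chi$ permutes them.

**Lemma 5.1.** *Let $V$ be moderate, with monodromy $\rho$ and fixed balanced character $\chi$.*

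1. *A gauge transformation of size polynomial in the neck lengths makes $\mathrm{tw}_{-\tau}\rho$ bounded.*
2. *Every filtration has degrees bounded above and satisfies $\operatorname{en}(F)\le\operatorname{en}_0(V)$.*

*Proof.* The character $\mathrm{tw}_\lambda\chi$ is polynomial in $\lambda$, so $\Lambda_\chi\otimes\mathbb C$ fixes $\chi$. Hence $\mathrm{tw}_{-\tau}\chi$ is bounded.

By the Kempf–Ness theorem, a fixed open ball meets every gauge orbit whose invariants satisfy a given bound. Consider the infimum of the sizes of the gauge transformations that move a point into this ball. It is a locally bounded semialgebraic function on a closed semialgebraic set, so it grows polynomially. This proves (1).

The logarithmic connections now converge to one on $C_0$. So the degrees of $F$ are bounded above, and we may assume that they are bounded. Take the limit of $F$ in $\mathcal Q$, and let $F_\nu$ be its saturation on $\bar C_\nu$.

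The limit of $F^p$ lies in the subsheaf of $\bigoplus F_\nu^p$ whose sections match at the nodes. Matching imposes at least $\operatorname{rk}F^p$ conditions at each node. Comparing Euler characteristics gives $\deg F^p\le\sum_\nu\deg F^p_\nu$. Now apply Lemma 2.1. ∎

**Proposition 5.2.** *Let $V$ be moderate on $C$, with a maximal filtration $F$ of bounded degrees. Cut the necks of length $\gtrsim Y$. Assume that the character on each piece $B_v$ is fixed and balanced. Choose finitely many points of $C$, including a point $b_v$ in a thick part of each piece.*

*Then there are punctured curves $X_v$, carrying local systems $V'_v$ with maximal filtrations $F'_v$, such that:*

1. *The parameters $(\mu,\tau)$ of $X_v$ and the gluing data of $V'_v$ are negligibly close to those of $B_v$ and $V|_{B_v}$. The characters of $V'_v$ and $V|_{B_v}$ are equal.*
2. *$F'_v\approx F$ at the chosen points. On the part $d\gtrsim Y$ of each leg of $B_v$, both are negligibly close to one constant filtration in the Deligne frame.*
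3. *After moving $b_v$ negligibly, the moduli of $(X_v,b_v)$ lie in a field $\mathbb K$ of sequences whose nonzero elements have size $e^{o(Y)}$.*

*Given finitely many such triples $(C,V,F)$ whose parameters on common pieces are negligibly close, the same curves $X_v$ can be used for all of them.*

*Proof. Step 1: Plücker sections.* Choose a point $p_\nu$ in each thick part, and a large fixed integer $m$. The space of sections of $(\det F^p)(m\sum p_\nu)$ has dimension at least $m\cdot\#\{\nu\}-O(1)$. Norm it by the $L^2$ norm on the thick parts, using moderate frames.

At either end of a neck $e$, the negative Laurent part of a unit section is $O(|t_e|Y_e^{O(1)})$. So the space converges to a space of the same dimension, consisting of sections on $\coprod\bar C_\nu$.

On each component the limit sections generate a sheaf of rank at most one. Hence each projection has dimension at most $m+O(1)$. These $O(1)$ terms do not depend on $m$, so for large $m$ every projection is nonzero. We can therefore choose a section $\phi=\phi_p$ of size $\asymp1$ on every thick part. It has a bounded number of zeros.

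On each piece, use the gauge of Lemma 5.1(1). The connection on the completed piece is then a member of a fixed holomorphic family on nodal curves. For large $m$, the bundle $(\bigwedge^{\operatorname{rk}F^p}V)(m\sum p_\nu)$ has no $H^1$ in this family. So its sections form a vector bundle, and Cousin problems can be solved with uniform bounds.

The negative Laurent parts of $\phi$ on the legs are negligible. Hence, on the half of each leg nearest the piece and on the rest of the piece, $\phi$ is negligibly close to a global section on the completed piece. Rescale both by $Y^{O(1)}$ so that this global section has norm $1$.

*Step 2: making the equations exact.* On each piece, write $\tau=\lambda+\tau^0$ with $\lambda\in\Lambda_\chi\otimes\mathbb C$ and $\tau^0$ bounded. Form one bounded vector $\mathbf a$ from the following data, for all pieces and all given triples:

* the parameters $\mu,t,\tau^0$ and the bounded gluing data $R$;
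* the coordinates of the global sections just constructed;
* the coordinates of those chosen points, and those zeros of the $\phi_p$, at which $d\ll Y$.

The holomorphic germs at $\lim\mathbf a$ that are negligible at $\mathbf a$ form a finitely generated ideal. By the Łojasiewicz inequality, there is $\mathbf a'\approx\mathbf a$ at which they all vanish. The values of all germs at $\mathbf a'$ then generate a field $\mathbb K$ as in (3). Negligibly close coordinates become equal, which gives the last assertion of the proposition.

An uncut neck has $|t_e|=e^{-o(Y)}$, so $t'_e/t_e\approx1$. Thus $\mathbf a'$ defines smooth curves $X_v$ with $\tau'\approx\tau$, local systems $V_v'$, and nonzero sections $\phi'_p$.

The following analytic equations hold at $\mathbf a$, and hence at $\mathbf a'$:
$$\operatorname{char}(\mathrm{tw}_{\tau^0}R)=\chi,\qquad t^{\ell^+}=e^{2\pi i\langle\ell,\tau^0\rangle}\,t^{\ell^-}\quad\text{for }\ell=\ell^+-\ell^-\in\Lambda_\chi^\perp.$$
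They give $\tau'-(\tau^0)'\in\Lambda_\chi\otimes\mathbb C$. So the character is unchanged, which proves (1).

The Plücker, incidence and transversality relations are polynomial differential identities. For the global sections, their Taylor coefficients at a thick point are germs that are negligible at $\mathbf a$. So these relations hold for the $\phi'_p$. After saturation, the $\phi'_p$ define filtrations $F'_v$.

*Step 3: counting zeros.* Fix $p$, and let $\epsilon>0$ range over sufficiently small fixed numbers.

Let $z$ be a coordinate centred at one of the perturbed points or at a cusp of $X_v$. Let $k$ be the order of $\phi'$ there. Its leading Taylor coefficient lies in $\mathbb K$, so
$$\log|\phi|=k\log|z|+o(Y)\quad\text{on }|z|=e^{-2\pi\epsilon Y}.\tag{5.1}$$
On these circles, the lines spanned by $\phi$ and $\phi'$ are negligibly close to one constant line.

First suppose that the centre is a perturbed point or a cusp of $C$. Let $P$ be the monic polynomial, of degree $n$, whose roots are the zeros of $\phi$ with $z$ negligible. By (5.1), $\log|\phi/P|=2\pi(n-k)\epsilon Y+o(Y)$ on the circle. The maximum principle, for two values of $\epsilon$, gives $n\le k$. If $n=k$, Cauchy's estimates show that the line spanned by $\phi/P$ is constant inside these circles, up to a negligible error.

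Next consider a cut neck, with orders $k,k'$ at its two ends. Let $P$ be the monic polynomial, of degree $n$, whose roots are the zeros of $\phi$ in the neck with $d\gtrsim Y$. Consider the maximum of $\log|z^{n-k}\phi/P|$ on the circle at distance $y$ from the first end. Call it $M(y)$ in the frame of the first end, and $M'(y)$ in the frame of the second.

Both functions are convex, and they differ by $O(\log Y_e)$. By (5.1), $M$ has slope $o(1)$ near $\epsilon Y$, while $M'$ has slope $2\pi(k+k'-n)+o(1)$ near $Y_e-\epsilon Y$. Hence $n\le k+k'$.

If equality holds, $M$ changes by $o(Y_e)$ between these points. By convexity its slope is $o(1)$ on $[\epsilon Y,3Y_e/4]$. The constant Laurent term then dominates up to the midpoint, with negligible relative error. The same holds from the other end.

Every zero of $\phi$ has now been counted. Summing gives $\deg F^p\le\sum_v\deg F_v'^p$. With Lemma 5.1(2),
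$$\operatorname{en}_0(V)=\operatorname{en}(F)\le\sum_v\operatorname{en}(F_v')\le\sum_v\operatorname{en}_0(V'_v)=\operatorname{en}_0(V).$$
So each $F_v'$ is maximal and every local count is an equality. This proves (2). ∎

## 6. Bounding the monodromy

Let $M$ be a variety that is a finite étale cover of $\mathcal M_{g,n}$. Let $\mathcal N$ be the set of pairs $(C,\chi)$, where $C\in M$ and $\chi$ is the character of a rank $r$ Hodge local system on $C$ that is *trivial modulo $3$*.

By (H1), the monodromy of such a system around a cusp or a long neck has eigenvalues of absolute value close to $1$. Its characteristic polynomial is integral, so the eigenvalues are roots of unity. Triviality modulo $3$ makes the monodromy unipotent. By Lemma 2.3, $\mathcal N$ is a closed analytic subset of a covering space of $M$.

We prove the following two theorems together, by induction on $3g-3+n$.

**Theorem 6.1.** *Let $C$ be a sequence of curves as in §2.2. Let $V$ be a sequence of rank $r$ Hodge local systems on them, trivial modulo $3$. Then the character $\chi$ of $V$ is fixed and balanced.*

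**Theorem 6.2.** *The normalization of $\mathcal N$ is an algebraic variety, possibly disconnected, that is finite over $M$.*

### 6.1. The induction for Theorem 6.1

Choose frames that are orthonormal for the Hodge metric at one point of each thick part. By (H1), the monodromy on the thick parts is bounded, and transport across a neck is polynomial in its length. Traces are integers, so the character on each thick part is fixed. This is Deligne's argument.

The variations converge to variations on the $C_\nu$. The region $d\ge K$ carries energy $O(1/K)$. Thus $V$ is moderate, and by (H2) its Hodge filtration is maximal and has bounded degrees.

Let $1=Y_0\ll Y_1\ll\dots\ll Y_h$, where $Y_1,\dots,Y_h$ represent the orders of magnitude of the neck lengths. A *piece of level $j$* is obtained by cutting the necks of length $\gg Y_j$. For each such piece $B$ we prove two statements.

* **(a)** $\chi|_B$ is fixed and balanced.
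* **(b)** Suppose $j<h$. Let $X$ be a punctured curve whose parameters $(\mu,\tau)$ are within $e^{-cY_{j+1}}$ of those of $B$, for a fixed $c>0$. If all constituents of $\chi|_B$ have maximal filtrations on $X$, then they underlie VHS on $X$.

For $j=0$, we have just proved (a), and (b) follows from Lemma 2.3. For $j=h$, (a) is the theorem.

Let $j\ge1$ and $Y=Y_j$. Apply Proposition 5.2 to the pieces $B_v$ of level $j-1$. By (2.1) and Lemma 5.1(2), the constituents of $V'_v$ have maximal filtrations. By (b) they underlie VHS on $X_v$. Lemmas 2.1 and 5.1(2) then give
$$\operatorname{en}(F'_v)=\operatorname{en}(V_v',X_v).$$

Theorem 6.2 is known for the topological type of $X_v$. So $(X_v,\chi|_{B_v},b_v)$ lifts to a point of the universal curve over the normalization of the corresponding $\mathcal N$. Let $S_v$ be the smooth locus of the smallest fixed subvariety that contains this point.

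The coordinates of the point are algebraic over $\mathbb K$. So every nonzero value of an algebraic function at the point has size $e^{o(Y)}$, and its depth in $S_v$ is $\ll Y$. By stable reduction we can choose a chart at this point that maps to the plumbing family. Thus §4 applies, and it gives a VMHS $\mathcal P_v$ on the family $\mathcal X_v\to S_v$.

Fix a piece $B$ of level $j$. Any path in $B$ is homotopic to a concatenation of segments within the $B_v$. Each segment joins $b_v$, in one direction or the other, to the midpoint of a cut neck or to an endpoint of the path.

For a given sequence of segment endpoints, from $x_0$ to $x_1$, let $\mathbb U$ be the tensor product of the corresponding fibres $\mathcal P_{v,x}$. We also allow finite direct sums of such spaces with the same $x_0,x_1$. Then $\mathbb U$ is the fibre of a fixed VMHS at a point of depth $\lesssim Y$, provided $d\lesssim Y$ at $x_0$ and $x_1$. Parallel transport, forwards and backwards, gives maps
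$$\rho:\mathbb U\to\operatorname{Hom}(V_{x_0},V_{x_1}),\qquad\check\rho:\mathbb U\to\operatorname{Hom}(V_{x_1},V_{x_0}).$$

Apply Proposition 4.5(1) to $V$ and its dual, transported to the truncated $X_v$. Apply Proposition 4.5(2) to $V'_v$ and its dual. If the endpoints were among the chosen points, Proposition 5.2 gives:
$$\rho\text{ and }\check\rho\text{ are bounded, and preserve }F\text{ up to a negligible error.}\tag{6.1}$$
To compare errors we have used that bases of paths, Deligne frames and orthonormal frames differ by factors $Y^{O(1)}$. This follows from (M1), Lemma 4.2 and (H1).

### 6.2. Proof of (a)

Choose finitely many loops in $B$, based at one $b_v$, whose traces determine characters of rank $r$. Choose $\mathbb U$ so that it contains these loops, and put
$$u=\operatorname{tr}\circ\rho\in\mathbb U^\vee.$$
This vector is integral, because it takes integer values on paths. By (6.1) it is bounded and negligibly close to $F^0$.

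As a chart, take the product of the charts of the $S_v$, together with one variable $\tau_e/2$ for each cut neck inside $B$. That variable locates the midpoint of the neck from both sides.

This chart parametrizes plumbed surfaces of the type of $B$. Each plumbing parameter is a unit times a monomial, so $\tau=Az+O(1)$ for an integer matrix $A$. Our loops give fixed multivalued flat sections of $\mathbb U$. The monodromy $z\mapsto z+\lambda$ acts on them by the multitwist $A\lambda$.

By Proposition 3.1(2), $u$ is fixed, so $\chi|_B$ is fixed. Moreover, $z$ is at bounded distance from the complex span of the integer vectors $\lambda$ that fix $u$. For these vectors $A\lambda$ fixes $\chi|_B$. Hence $\chi|_B$ is balanced.

### 6.3. Proof of (b)

Let $L_i$ be the constituents of $\chi|_B$, with their maximal filtrations on $X$. Take $b=b_v$ for some $v$. Define $\mathcal G$ on $X$ as in (4.3), and let $m$ be its rank. It has the flat Hermitian form $Q(a,a')=T(a,\bar a')$.

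The filtrations of the $L_i$ induce a filtration $F'$ of $\mathcal G_{\mathbb C}=\bigoplus\mathcal Hom(L_{i,b},L_i)$. It satisfies
$$\dim F'^p+\dim F'^{1-p}=m.\tag{6.2}$$
By (H3), it suffices to show that $Q$ polarizes $F'$ at every point $x$.

**Points with $d(x)\lesssim Y$.** Repeat the construction of §6.1, applying Proposition 5.2 simultaneously to $(C,V)$ and to the $(X,L_i)$, with $x$ among the chosen points. Choose $\mathbb U$, for paths from $b$ to $x$, so that the natural map $\varpi:\mathbb U\to\mathcal G_x$ is onto. As in (6.1), $\varpi$ maps $F$ to $F'$ up to a negligible error.

Give $\mathcal G_x$ the quotient norm. A tilde will denote a limit in orthonormal frames.

*Step 1: $\tilde\rho$ factors through $\tilde{\mathcal G}$.* Split a composition series of $V|_B$ orthogonally, and put $\beta=D-D_{\rm gr}$. The legs of $B$ have length $\gg Y$. So Lemma 4.1(1), at a larger scale, gives $\|\beta\|_2\ll Y^{-1/2}$. By equicontinuity on rescaled discs, $|\beta|\ll1/d$ where $d\lesssim Y$.

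Conjugate $D$ by a block scalar matrix that multiplies the blocks of $\beta$ by positive powers of $K$. If $K\to\infty$ slowly enough, the resulting connection is still controlled. By Proposition 4.5(1), the conjugate of $\rho$ is still bounded. So the off-diagonal blocks of $\rho$ are $O(1/K)$. The diagonal blocks factor through $\mathcal G_x$, which proves the claim.

*Step 2: the trace form does not degenerate.* On $\mathbb U$ we have $T(a,a')=\operatorname{tr}(\check\rho(a')\rho(a))$. This form has rank $m$. By (6.1), the tensor $\bigwedge^mT$ satisfies the hypotheses of Proposition 3.1. Hence its limit does not lie in $F^1$.

In particular, $\tilde T$ is nondegenerate on $\tilde{\mathcal G}$. So $\tilde\rho$ embeds $\tilde{\mathcal G}$ in the polarized Hodge structure
$$\tilde{\mathcal H}=\operatorname{Hom}(\tilde V_b,\tilde V_x)=\bigoplus_p\tilde{\mathcal H}^p,$$
compatibly with the Hermitian forms.

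*Step 3: $\tilde{\mathcal G}$ is a Hodge substructure.* Let $J^p=\tilde\varpi(F^p\tilde{\mathbb U})$, so that $J^p\subset\tilde F'^p$. The tensor $\bigwedge^m\tilde T$ is the square of a Plücker vector of $\tilde{\mathcal G}^\vee\subset\tilde{\mathbb U}^\vee$. Since it is not in $F^1$,
$$\sum_p p\dim\mathrm{gr}_J^p\ge0.$$
By (6.2), the same sum for $\tilde F'$ is $0$. Hence $J=\tilde F'$.

By (6.1), $J^p\subset\tilde{\mathcal H}^{\ge p}$. Complex conjugation on $\mathbb U$ is bounded by (M1). Also, $\rho(\bar a)$ is the adjoint of $\check\rho(a)$ for the flat polarization of $V$. Therefore $\overline{J^{1-p}}\subset\tilde{\mathcal H}^{\le p-1}$.

By (6.2) it follows that $\tilde{\mathcal G}=J^p\oplus\overline{J^{1-p}}$ for every $p$. So $\tilde{\mathcal G}$ is a graded subspace of $\tilde{\mathcal H}$, with induced filtration $\tilde F'$. It is therefore polarized by $\tilde Q$. Hence $Q$ polarizes $F'_x$.

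**Points with $d(x)\gg Y$.** These lie on the legs. We verify the hypotheses of Lemma 2.2, using an orthonormal frame for the quotient norm at the point $\zeta=iY$ of the leg.

The monodromy logarithm $N$ acts on the last tensor factor of $\mathbb U$. By (M2), $|N|_Y\lesssim1/Y$, and $N$ lies in $F^{-1}$ up to a negligible error.

Suppose $N^l$ has rank $k$ on $\mathcal G$. The $k$-th exterior power of the form $T(N^la,a')$ is integral and nonzero. It is nearly in $F^{-lk}$, and its norm is $\lesssim Y^{-lk}$. After a Tate twist, Proposition 3.1(1) shows that its norm is $\asymp Y^{-lk}$. So $(YN)^l$ keeps its rank in the limit. This is hypothesis (1).

For fixed $y\ge1$ we have $e^{iy\tilde N}\tilde F=\lim F'(iyY)$. We already know that $F'$ is a VHS where $d\lesssim Y$. By (H1), $F'(iyY)$ stays at bounded distance from $F'(iY)$ in the period domain. So the limit is polarized, which is hypothesis (2).

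Hypothesis (3) follows from Proposition 5.2(2) and the Schwarz lemma. This proves (b), and hence Theorem 6.1. ∎

### 6.4. Proof of Theorem 6.2

Consider the sector $\mathfrak S=\{|\operatorname{Re}\tau_e|<1\}$ over a plumbing neighbourhood of a stable curve. By Theorem 6.1, if the neighbourhood is small enough, then:

* $\mathfrak S$ meets only finitely many of the loci $H_\chi$;
* $\mathrm{tw}_{-\tau}\chi$ is bounded on each $H_\chi\cap\mathfrak S$.

Indeed, a failure of either statement in arbitrarily small neighbourhoods would give a sequence contradicting that theorem.

Finitely many such sectors, with various markings, cover $M$. Hence $\mathcal N\to M$ is finite, and locally it is a finite disjoint union of closed embeddings.

We claim that $H_\chi\cap\mathfrak S$ is definable in the o-minimal structure $\mathbb R_{\rm an,exp}$. Let $L$ be a constituent of $\chi$. Choose a compact semialgebraic set in $\mathcal R$ that meets the gauge orbit of $\mathrm{tw}_{-\tau}L$ for every point of $H_\chi\cap\mathfrak S$.

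Consider the tuples $(\mu,\tau,R,F)$ such that $R$ lies in this compact set, $\mathrm{tw}_\tau R\cong L$, and $F\in\mathcal Q$ satisfies the degree bounds of (H2). They form a definable set, since $\mathcal Q$ is analytic and proper over the parameters $(\mu,t,R)$.

By Lemma 2.3, the tuples for which $F$ is a Hodge filtration form a union of connected components. This union is definable. Projecting to $\mathfrak S$ and intersecting over all $L$ proves the claim.

Each $H_\chi\cap\mathfrak S$ therefore has finitely many irreducible components, all definable. So $\mathcal N$ has finitely many irreducible components. The image of each in $M$ is closed, analytic and definable. By the o-minimal Chow theorem of Peterzil–Starchenko [PS], such a subset is algebraic.

Over the smooth locus of its image, the normalization of each component is finite étale. By the Riemann existence theorem and uniqueness of normalization, it is algebraic and finite over $M$. ∎

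## 7. Proofs of the main theorems

**Proposition 7.1.** *Let $\mathcal C\to S$ be an algebraic family of hyperbolic pointed curves. There is a variety $Z$, finite over $S$ and possibly disconnected, with a locally constant family of characters of rank $r$ Hodge local systems on the fibres. Every such character on every fibre occurs at some point of $Z$.*

*Proof.* After a finite étale base change, there is a fibrewise finite étale Galois cover $\mathcal C'\to\mathcal C$ that trivializes all rank $r$ local systems modulo $3$. We may also assume that $\mathcal C'$ is classified by a map to the variety $M$ of its type. Pull back the normalization of $\mathcal N$ to obtain a variety $Z'$ finite over $S$.

A semisimple local system on a fibre of $\mathcal C$ is a summand of the pushforward of its pullback to $\mathcal C'$. So it underlies a VHS if and only if its pullback does. For the same reason, only finitely many semisimple systems have a given pullback.

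The characters of $\mathbb Z$-local systems that extend the characters on $Z'$ therefore form a finite covering space $Z\to Z'$. It is algebraic by the Riemann existence theorem. ∎

**Proof of Theorem A.** Use the Lefschetz theorem and Noetherian induction. After replacing $S$ by a possibly disconnected variety that surjects onto it, there is a family of hyperbolic curves $\mathcal C\to\mathcal Y$ that is surjective on fundamental groups of fibres.

The variety $Z$ of Proposition 7.1 has finitely many connected components. So there are finitely many characters up to parallel transport. Hodge local systems are semisimple. By the Jordan–Zassenhaus theorem, each character comes from only finitely many of them. ∎

**Proof of Theorem B.** By [Si3, Theorem 12.1], the locus is closed analytic and proper over $S$, and it maps holomorphically to $M_{Dol}$. Its fibres over $S$ are finite. So it suffices to show that the locus and the graph of this map are constructible.

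This can be checked after a surjective base change. We may therefore assume that there is a section $b$ and a family of projective curves $\mathcal C\to\mathcal Y$ as above.

The points of $Z$ at which the local system descends to the fibre of $\mathcal Y$ form a union of connected components. By [Si2, Corollary 4.3], a local system on that fibre underlies a VHS if its restriction to the curve does. So these components parametrize exactly the non-abelian Hodge locus. Replace them by a resolution $Z_1$.

At a point of $Z_1$, write the local system as $V=\bigoplus L_i^{m_i}$. Then
$$\bigoplus_i\mathcal Hom(L_{i,b},L_i)^{\oplus\, r!\,m_i/\operatorname{rk}L_i}$$
defines a local system on the total space $\mathcal Y\times_SZ_1$. Its restriction to each fibre is $V^{\oplus r!}$.

By Deligne's Riemann–Hilbert correspondence it is an algebraic flat bundle. It therefore gives a morphism $Z_1\to M_{dR}(\mathcal Y/S,r\cdot r!)$. The non-abelian Hodge locus is the preimage of the image of $Z_1$ under the injective morphism $V\mapsto V^{\oplus r!}$. Hence it is constructible.

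Finally, the Higgs bundle of a VHS is $\lim_{t\to0}t\cdot V$ for the algebraic $\mathbb G_m$-action on the Hodge moduli space [Si3]. This limit map has constructible graph. ∎

**Proof of Theorem C.** Apply Proposition 7.1 to the universal curve over $M$. The pairs consisting of a curve and a Hodge character form a closed analytic subset of a covering space of $M$. The variety $Z$ maps finitely onto this subset.

Each irreducible component of $H_\rho$ covers an irreducible component of the subset. So its image in $M$ is the image of one of the finitely many irreducible components of $Z$. ∎

**Proof of Corollary D.** Suppose an $\mathcal O_K$-local system has infinite monodromy and rank less than $2\sqrt{g+1}$, and underlies a VHS under every embedding of $K$. Restriction of scalars gives a Hodge local system $\rho$ of bounded rank. By [LL], $H_\rho$ is a proper analytic subset of Teichmüller space. By Theorem C, the images of all such $H_\rho$ lie in finitely many proper closed subvarieties of $\mathcal M_{g,n}$. ∎
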